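\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{mathtools,amssymb,amsthm,fullpage,hyperref}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\q}{{q^*}}
\newcommand{\p}{{p^*}}
\newcommand{\ga}{\gamma_{\mathrm{ann}}}
\newcommand{\gq}{\gamma_{\mathrm{que}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Equality of quenched and annealed Lyapunov exponents for random walks in a random potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

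\begin{document}

\begin{abstract}
We consider the probability that a simple random walk on $\Z^d$, killed at a positive rate and by an i.i.d.\ potential, reaches a distant hyperplane. At every strength of the disorder, the ratio of this probability to its mean either stays bounded away from zero and infinity or decays exponentially. Thus the quenched and annealed Lyapunov exponents agree exactly in weak disorder. We show that this happens if and only if the moment of order $1+\frac2{d-1}$ of the ratio grows subexponentially. For $d\geq4$, weak disorder still holds at the transition, where the critical moment exponent equals $1+\frac2{d-1}$.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}

A random walk that is killed by a random potential is exponentially unlikely to travel far. The rate of decay in a typical potential is the \emph{quenched} Lyapunov exponent, and the rate after averaging over the potential is the \emph{annealed} one, see \cite{S98,Z98,F07}. The walk conditioned to cross is known as a \emph{stretched} or \emph{semi-directed polymer}. A basic problem about this model is to decide when the two exponents agree, and what their equality says about the crossing probability itself.

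\smallskip A priori, equality of the exponents allows the quenched probability to be smaller than the annealed one by any subexponential factor. For directed polymers, Junk and Lacoin \cite{JL24,JL25b} recently showed that no such intermediate behavior occurs, which settled a long-standing conjecture. Their proof relies on the martingale formed by the partition functions and on the evolution of the endpoint distribution. Neither is available for a walk that may revisit sites. To our knowledge, equality of the exponents for the stretched polymer has only been understood for weak potentials, through second moment computations.

\smallskip In this paper we prove the dichotomy for the stretched polymer in every dimension, in every direction and at every strength of the potential. We also give a necessary and sufficient condition for equality of the exponents.

\subsection{Definition of the model}

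Let $d\geq2$ and let $((V(x))_{x\in\Z^d},\P)$ be i.i.d., with values in $[0,\infty)$ and not almost surely constant. No moment assumption is made. Fix a killing rate $\lambda>0$ and a unit vector $\ell\in\R^d$. Let $(S,P)$ be the simple random walk started at the origin and $T_n\coloneqq\inf\{k\geq0:S_k\cdot\ell\geq n\}$. For $\beta\geq0$, set
\[
u_n\coloneqq E\Big[\exp\Big(-\sum_{k<T_n}\big(\lambda+\beta V(S_k)\big)\Big)\Big],\qquad W_n\coloneqq\frac{u_n}{\E u_n}.
\]
The annealed and quenched point-to-hyperplane exponents are
\[
\ga\coloneqq\lim_{n\to\infty}-\frac1n\log\E u_n,\qquad\gq\coloneqq\liminf_{n\to\infty}-\frac1n\log u_n.
\]
The second is almost surely constant, and it is a limit if $V$ is integrable \cite{Z98,F07}. Always $\gq\geq\ga\geq\lambda$. We say that \emph{weak disorder} holds if
\begin{equation}\label{eq:WD}\tag{WD}
0<\inf_{n\in\N}W_n\leq\sup_{n\in\N}W_n<\infty\qquad\text{almost surely.}
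\end{equation}
Clearly \eqref{eq:WD} implies $\gq=\ga$. The known results can be summarized as follows. The cited papers make various further assumptions on $V$ and $\ell$, and we do not use them.

\begin{thmx}\label{thmx:known}
\begin{itemize}
\item[(i)] If $d\geq4$ and $\beta$ is small, then $\gq=\ga$ \cite{F08,Zy09}, and $W_n$ converges in $L^2$ to a positive limit \cite{IV12a}.
\item[(ii)] If $d\in\{2,3\}$ and $\beta>0$, then $\gq>\ga$ \cite{Zy13,IV12b}.
\end{itemize}
\end{thmx}

Following \cite{J22}, we introduce two critical exponents,
\[
\p(\beta)\coloneqq\sup\Big\{p\geq1:\sup_n\E W_n^p<\infty\Big\},\qquad
\q(\beta)\coloneqq\sup\Big\{p\geq1:\E W_n^p=e^{o(n)}\Big\}.
\]
They satisfy $1\leq\p\leq\q\leq\infty$. We also write
\[
p_d\coloneqq1+\frac2{d-1}.
\]

\subsection{Main result and related literature}

\begin{theorem}\label{thm:main}
For every $\beta>0$, exactly one of the following holds.
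\begin{itemize}
\item[(i)] $\q=1$, and $W_n$ almost surely decays exponentially.
\item[(ii)] $\q\geq p_d$, \eqref{eq:WD} holds and $\p\wedge2=\q\wedge2$.
\end{itemize}
In particular,
\[
\gq=\ga\quad\Longleftrightarrow\quad\text{\eqref{eq:WD}}\quad\Longleftrightarrow\quad\E W_n^{p_d}=e^{o(n)}.
\]
\end{theorem}

Our second result concerns the transition. Let $\mathcal W\coloneqq\{\beta\geq0:\gq=\ga\}$, viewed as a subset of the space $[0,\infty)$.

\begin{theorem}\label{thm:transition}
Assume $d\geq4$. The set $\mathcal W$ is closed and contains a neighborhood of $0$. At each of its boundary points, \eqref{eq:WD} holds, $\p=\q=p_d$, and
\[
\P\big({\textstyle\sup_n}W_n\geq u\big)\leq Cu^{-p_d}\qquad\text{for all }u\geq1.
\]
\end{theorem}

It follows that the second moment does not locate the transition.

\begin{corollary}\label{cor:beyond}
Assume $d\geq4$ and that $\beta_{cr}\coloneqq\sup\{\beta:[0,\beta]\subseteq\mathcal W\}$ is finite. There is $\eps>0$ such that, for all $\beta\in[\beta_{cr}-\eps,\beta_{cr}]$, weak disorder holds while $\E W_n^2$ grows exponentially.
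\end{corollary}

\begin{proof}
We have $\q(\beta_{cr})=p_d<2$. By Lemma~\ref{lem:q} below, the set $\{\beta:\q<2\}$ is open and the second moment grows exponentially on it.
\end{proof}

\begin{remark}
The criterion gives explicit conditions for $\gq>\ga$. Let $\ell=e_1$ and $m(\beta)\coloneqq\E e^{-\beta V(0)}$. Before time $T_n$ the walk visits at least $n$ sites, so $\ga\geq\lambda-\log m(\beta)$. Applying Lemma~\ref{lem:q} to the path with the single step $e_1$, we get $\gq>\ga$ whenever $m(p_d\beta)>(2d\,m(\beta))^{p_d}$. For instance, $\beta_{cr}<\infty$ if $V(0)$ is uniform on $[0,1]$.
\end{remark}

For the directed polymer in transversal dimension $D$, Junk \cite{J22} proved that $\p\geq1+2/D$ in weak disorder and that $\p=\q$ outside the $L^2$-phase, for environments that are bounded above. The equivalence of strong and very strong disorder and the value of $\p$ at the critical point are due to Junk and Lacoin \cite{JL24,JL25b}, as is the tail behavior of the partition function \cite{JL25a}. The theorems above are the counterparts of these results for non-directed walks, with $D=d-1$. For later developments in the directed case see \cite{L25,JL26}. Our proofs also recover the statements about the exponents in Theorem~\ref{thmx:known}, for which we claim no novelty.

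\subsection{Strategy}

The main idea comes from \cite{J22}. If $\q<\infty$, there are \emph{exceptional sites}: short stretches of the potential that multiply the partition function by a large factor $t$ and have probability about $t^{-\q}$. Conversely, restarting the polymer at a stopping time shows that large point-to-point partition functions cannot be more likely than this. In \cite{J22} the exceptional sites produce fluctuations, and the quadratic variation is estimated by sorting its terms according to their size.

\smallskip We use exceptional sites to count those terms. Suppose that the normalized point-to-point partition function at some site is at least $s$. With probability about $(s/u)^\q$, an exceptional stretch starts there and raises it to $u$. But the value $u$ is reached anywhere with probability at most $u^{-\q}$. Hence the expected number of such sites, in the whole space, is at most about $s^{-\q}$. This is Proposition~\ref{prop:count}. It replaces the localization arguments of \cite{J22,JL24}, and it needs only supermultiplicativity and independence. It has three consequences.

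\begin{theorem}\label{thm:count}
\begin{itemize}
\item[(i)] If $\q=1$, then $W_n$ almost surely decays exponentially.
\item[(ii)] If $\q>1$, then $\q\geq p_d$.
\item[(iii)] If $\q<2$, then $\P(\sup_nW_n\geq u)\leq Cu^{-\q}$ for all $u\geq1$.
\end{itemize}
\end{theorem}

For (iii) we need a martingale. Because of the killing, the part of a path between its first and its last crossing of a hyperplane has a weight that is summable uniformly in the potential. This makes $W_n$ comparable to a Doob martingale whose increments behave as in a directed model.

\smallskip When $\q\geq2$, the count does not control the quadratic variation. We then use a finite-size criterion, modelled on the fractional moment method of \cite{DGLT09}. The criterion also gives stability in $\beta$.

\begin{theorem}\label{thm:stable}
\begin{itemize}
\item[(i)] If $d\in\{2,3\}$ and $\beta>0$, then $\q<2$.
\item[(ii)] Assume $d\geq4$ and $\q(\beta)>p_d$. There is $p\in(p_d,2]$ such that $(W_n)$ is $L^p$-bounded for all $\beta'$ in a neighborhood of $\beta$. One can take $p=2$ if $\q(\beta)>2$, and $p$ arbitrarily close to $\q(\beta)$ otherwise.
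\end{itemize}
\end{theorem}

The main results follow from these two theorems and two facts proved in Section~\ref{sec:prelim}: boundedness in $L^p$ for some $p>1$ implies \eqref{eq:WD} (Lemma~\ref{lem:WD}), and $\q\geq p$ is a closed condition in $\beta$ that is equivalent to $\E W_n^p=e^{o(n)}$ (Lemma~\ref{lem:q}).

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:transition}]
If $\q=1$, apply Theorem~\ref{thm:count}(i). Otherwise $\q\geq p_d$. If $\q<2$, Theorem~\ref{thm:count}(iii) gives $\p=\q>1$. If $\q\geq2$, Theorem~\ref{thm:stable}(i) forces $d\geq4$, so $\q>p_d$ and Theorem~\ref{thm:stable}(ii) gives $\p\geq2$. This proves Theorem~\ref{thm:main}.

Since $\q(0)=\infty$, we obtain $\mathcal W=\{\beta:\q(\beta)\geq p_d\}$, which is closed. For $d\geq4$, every $\beta$ with $\q(\beta)>p_d$ is an interior point by Theorem~\ref{thm:stable}(ii). At a boundary point we therefore have $\q=p_d<2$, and Theorem~\ref{thm:count}(iii) applies.
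\end{proof}

\subsection{Limitations and extensions}

The assumption $\lambda>0$ is used throughout. The case $\lambda=0$ is not covered unless $\beta V$ is bounded below by a positive constant, which can then be moved into $\lambda$. We also exclude hard obstacles, $V=\infty$. We prove that $W_n$ stays bounded away from $0$ and $\infty$, but we do not address its convergence. Finally, the stretched polymer has no known monotonicity in $\beta$, and we do not show that $\mathcal W$ is an interval. This is why Theorem~\ref{thm:transition} is stated for all boundary points.

\subsection{Outline and conventions}

Section~\ref{sec:prelim} compares the model with a directed one. Theorem~\ref{thm:count} is proved in Section~\ref{sec:count} and Theorem~\ref{thm:stable} in Section~\ref{sec:stable}. The appendix proves the annealed estimates of Proposition~\ref{prop:OZ}.

\smallskip We write $|x|$ for the $\ell^1$-norm. The positive constants $c,C$ may change from line to line and may depend on the parameters of the model, on the order of the moment considered and on $\eps$. In Sections~\ref{sec:prelim} and~\ref{sec:criterion} and in the appendix they can be chosen uniformly for $\beta$ in a bounded set.

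\section{Comparison with a directed model}\label{sec:prelim}

\subsection{Bridges}

A nearest-neighbor path $\pi=(\pi_0,\dots,\pi_m)$ has weight
\[
w_0(\pi)\coloneqq\prod_{i=0}^{m-1}\frac1{2d}e^{-\lambda-\beta V(\pi_i)}.
\]
For every potential, the paths of length $m$ from a given site have total weight at most $e^{-\lambda m}$. We call $x\cdot\ell$ the \emph{level} of $x$. One step changes the level by at most $1$. Let
\[
L_k\coloneqq\{x:k\leq x\cdot\ell<k+1\},\qquad\F_k\coloneqq\sigma(V(x):x\cdot\ell<k).
\]
A path is \emph{stopped at level $n$} if its last site is its first site of level at least $n$. It is a \emph{bridge} if $m\geq1$, if $\pi_0\cdot\ell\leq\pi_i\cdot\ell<\pi_m\cdot\ell$ for all $i<m$, and if it does not return to $\pi_0$. A concatenation of bridges is a bridge, and the weights of the pieces depend on disjoint slabs.

\begin{lemma}\label{lem:mean}
Let $v_n$ be the contribution of bridges to $u_n$. The limit $\gamma\coloneqq\ga$ exists and is continuous in $\beta$, and for all real $n>0$,
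\[
ce^{-\gamma n}\leq\E v_n\leq\E u_n\leq Ce^{-\gamma n}.
\]
\end{lemma}

\begin{proof}
Both $u_n$ and $v_n$ are non-increasing in $n$, and $\E v_2\geq c$. Cut a path after its last visit to its lowest level, at a site $x$ say. The first part has total weight at most $Ce^{-\lambda|x|}$, and the second part is a bridge that must gain a height of at least $n$. Hence $\E u_n\leq C\E v_n$. Concatenating bridges gives $\E v_{n+m}\geq\E v_n\,\E v_m$ for $n,m\geq1$.

Next, cut a path stopped at level $n+m$ at its first site $z$ of level at least $n$, and at the site $z'$ that follows its last visit below level $n$. The middle part has total weight at most $Ce^{-\lambda|z-z'|}$, and the outer parts use disjoint sets of sites. Hence
\[
\E u_{n+m}\leq C\,\E u_n\,\E u_{m-1}\leq C'\,\E u_n\,\E u_m,
\]
where the last step uses the previous paragraph. Fekete's lemma now gives the existence of $\gamma$ and the bounds. They show that $\gamma$ is a locally uniform limit of continuous functions of $\beta$.
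\end{proof}

From now on, a path carries the tilted weight $w(\pi)\coloneqq e^{\gamma(\pi_m-\pi_0)\cdot\ell}w_0(\pi)$. We use the following total weights.
\begin{itemize}
\item $G(x,y)$ is the weight of all paths from $x$ to $y$, and $Z(x,y)$ that of the bridges. We set $Z(x,x)\coloneqq1$ and $Z(x)\coloneqq Z(0,x)$.
\item $U_n(x)$ is the weight of all paths from $x$ stopped at level $n$, and $B_n(x)$ that of the bridges. Both equal $1$ if $x\cdot\ell\geq n$. We omit $x$ if $x=0$.
\item For $z\in L_k$, $G_k(x,z)$ is the weight of the paths from $x$ to $z$ that are stopped at level $k$, and $Z_k(z)$ is that of the bridges among them when $x=0$. We set $Z_0(z)\coloneqq\mathbf 1_{z=0}$. These are $\F_k$-measurable, and $B_k=\sum_{z\in L_k}Z_k(z)$.
\item $G^k(z,y)$ and $U_n^k(z)$ are defined like $G$ and $U_n$, using only paths that stay at levels at least $k$. They are independent of $\F_k$.
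\end{itemize}
By Lemma~\ref{lem:mean},
\begin{equation}\label{eq:mean}
c\leq\E B_n(x)\leq\E U_n(x)\leq C\qquad\text{and}\qquad cU_n\leq W_n\leq CU_n.
\end{equation}
If the levels of $x,y,z$ increase, then
\begin{equation}\label{eq:super}
Z(x,z)\geq Z(x,y)Z(y,z),
\end{equation}
and the two factors are independent. For every potential,
\begin{equation}\label{eq:apriori}
G(x,y)\leq Ce^{\gamma(y-x)\cdot\ell-\lambda|y-x|}.
\end{equation}
Fix a kernel $\theta(x)\coloneqq Ce^{-\lambda|x|}$ such that $G(x,y)\leq\theta(y-x)$ whenever $(y-x)\cdot\ell\leq2$. We use without comment that $\sum_x(\theta*g)(x)^p\leq C\sum_xg(x)^p$ for all $g\geq0$ and $p>0$.

\smallskip Cutting a path when it first reaches level $k$ gives, for $y\in L_k$ and $x\cdot\ell<k+1$,
\begin{equation}\label{eq:first}
G(x,y)\leq\sum_{z\in L_k}G_k(x,z)\theta(y-z),\qquad Z(y)\leq\sum_{z\in L_k}Z_k(z)\theta(y-z).
\end{equation}
In particular $\sum_{y\in L_k}\E G(x,y)\leq C$. Cutting after the last visit below level $k$, if there is one, gives, for $x\in L_{k-1}\cup L_k$, $y\cdot\ell\geq k$ and $n\geq k$,
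\begin{equation}\label{eq:last}
G(x,y)\leq\sum_{z\in L_k}\theta(z-x)G^k(z,y),\qquad U_n(x)\leq\sum_{z\in L_k}\theta(z-x)U^k_n(z).
\end{equation}
Cutting at the first visit to the highest level, and at the last visit to the lowest level before that, gives
\begin{equation}\label{eq:both}
G(x,y)\leq\sum_{x',y'}\theta(x'-x)Z(x',y')\theta(y-y').
\end{equation}
Finally, for $n,r\geq0$,
\[
U_n\leq\sum_{x\cdot\ell\leq0}\theta(x)e^{\gamma x\cdot\ell}B_n(x),\qquad B_{n+r}\leq Ce^{\gamma r}B_n,\qquad U_{n+r}\leq Ce^{\gamma r}U_n.
\]
Since $B_n(x)$ has the law of $B_{n-x\cdot\ell}$, it follows that
\begin{equation}\label{eq:UB}
\E B_n^p\leq\E U_n^p\leq C\,\E B_n^p\qquad\text{for every }p>0.
\end{equation}
Moreover, each $\sup_nB_n(x)$ is stochastically dominated by $CB^*$, where $B^*\coloneqq\sup_{k\geq0}B_k$ with $k$ ranging over integers. Hence moment bounds and polynomial tail bounds for $B^*$ carry over to $\sup_nW_n$.

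\subsection{Moments}

Let $\kappa(p)\coloneqq(p-1)(d-1)/2$, so that $\kappa(p)>1$ if and only if $p>p_d$. The next estimates belong to the Ornstein--Zernike theory of the annealed model \cite{IV08}. We need them uniformly in $\beta$ and include a proof in the appendix.

\begin{proposition}\label{prop:OZ}
\begin{itemize}
\item[(i)] $\E G(0,x)\leq C(1+|x|)^{-(d-1)/2}$ for all $x$.
\item[(ii)] For $p\geq1$ and all large $n$, $\sum_{n/5\leq x\cdot\ell\leq n}(\E Z(x))^p\geq cn^{1-\kappa(p)}$.
\end{itemize}
\end{proposition}

\begin{lemma}\label{lem:q}
Let $p\geq1$. If $\E Z(x)^p\leq1$ for all $x$, then $\E W_n^p$ grows at most polynomially. Otherwise it grows exponentially. The first case occurs if and only if $p\leq\q$, and the set $\{\beta:\q(\beta)\geq p\}$ is closed.
\end{lemma}

\begin{proof}
In the first case, \eqref{eq:apriori} gives $\|B_n\|_p\leq\sum_{y\in L_n}\|Z(y)\|_p\leq Cn^d$. If $\E Z(x)^p>1$, then $\E Z(jx)^p$ grows exponentially in $j$ by \eqref{eq:super}, and $Z(y)\leq CB_n$ for $y\in L_n$ by \eqref{eq:first}. Now use \eqref{eq:UB}. The remaining claims hold because $\E Z(x)^p$ is continuous in $(p,\beta)$ by dominated convergence.
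\end{proof}

\subsection{A substitute for the martingale}\label{sec:martingale}

Let $X$ be the total weight of a family of paths. Changing $V(x)$ changes $X$ by at most the weight of the paths in the family that visit $x$ before their last step, evaluated with $V(x)=0$. Split such a path at its first visit to $x\in L_k$. Bound the first part as in \eqref{eq:first} at level $k$, and the second part by \eqref{eq:last} at level $k+1$. These bounds hold for every potential and do not involve the potential on $L_k$. If the potential is revealed site by site, the increment at $x$ of the Doob martingale of $X$ is at most the conditional expectation of their product. We combine this observation with the inequality
\begin{equation}\label{eq:vBE}
\E\Big|\sum_iD_i\Big|^p\leq C\sum_i\E|D_i|^p\qquad(1\leq p\leq2)
\end{equation}
for martingale differences $D_i$, see \cite{vBE65}.

\begin{lemma}\label{lem:martingale}
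Fix $N\in\N$ and let $M_k\coloneqq\E[B_N|\F_k]$. Then $cB_k\leq M_k\leq CB_k$ for $0\leq k\leq N$. For $p\in[1,2]$ and every $(\F_k)$-stopping time $\tau$,
\begin{equation}\label{eq:QV}
\E M_{\tau\wedge N}^p\leq C+C\,\E\sum_{k<\tau\wedge N}\sum_{y\in L_k}Z_k(y)^p.
\end{equation}
The constants do not depend on $N$.
\end{lemma}

\begin{proof}
We have $\sum_{y\in L_k}Z_k(y)B_N(y)\leq B_N\leq\sum_{y\in L_k}Z_k(y)U_N(y)$. The first claim follows from \eqref{eq:mean} and \eqref{eq:last}. Now reveal the layers $L_0,L_1,\dots$ in turn, each in an arbitrary order. Changing the potential at $x\in L_k$, $k<N$, changes $B_N$ by at most
\[
\Big(\sum_{y\in L_k}Z_k(y)\theta(x-y)\Big)\Big(\sum_{z\in L_{k+1}}\theta(z-x)U_N^{k+1}(z)\Big).
\]
The second factor is independent of $\F_{k+1}$ and has mean at most $C$. So the martingale increment at $x$ is at most $C(\theta*Z_k)(x)$ in absolute value. Multiply it by $\mathbf 1_{\tau>k}$ and apply \eqref{eq:vBE}.
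\end{proof}

\begin{lemma}\label{lem:WD}
If $\sup_n\E W_n^p<\infty$ for some $p>1$, then \eqref{eq:WD} holds.
\end{lemma}

\begin{proof}
Doob's inequality and Lemma~\ref{lem:martingale} give $B^*\in L^p$, so $\sup_nW_n<\infty$. By \eqref{eq:mean} and H\"older's inequality, there is $\delta>0$ with $\P(B_N\geq\delta)\geq2\delta$ for all $N$. Stopping $M$ when $B_k$ first drops to $\eps$ or below gives
\[
\P\Big(B_N\geq\delta,\ \min_{k\leq N}B_k\leq\eps\Big)\leq C\eps/\delta.
\]
For small $\eps$ we obtain $\P(\inf_kB_k\geq\eps)\geq\delta$, so $\inf_nW_n>0$ with positive probability. This event is invariant under shifts of the potential, because the walk can step to any neighbor with positive weight and $\E u_{n+1}\geq c\,\E u_n$. By ergodicity it has probability one.
\end{proof}

\section{Proof of Theorem~\ref{thm:count}}\label{sec:count}

Throughout this section we assume $\q<\infty$, as otherwise there is nothing to prove. For $u\geq2$, define the stopping times
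\[
\sigma_u\coloneqq\inf\Big\{k:\max_{y\in L_k}Z_k(y)\geq u\Big\},\qquad\tau_u\coloneqq\inf\{k:B_k\geq u\}\leq\sigma_u.
\]

\subsection{Tail bounds and exceptional sites}

The next two lemmas adapt the restart construction and the exceptional sites of \cite{J22}.

\begin{lemma}\label{lem:restart}
It holds that $\P(\sigma_u<\infty)\leq u^{-\q}$.
\end{lemma}

\begin{proof}
Fix $K$. On $\{\sigma_u\leq K\}$, choose a maximizing site $y$ in an $\F_{\sigma_u}$-measurable way. By \eqref{eq:apriori} we have $|y|\leq R$ for some $R=R(K)$. The potential at levels at least $y\cdot\ell$ is independent of $\F_{\sigma_u}$, so we can repeat the experiment from $y$. By \eqref{eq:super}, with probability at least $\P(\sigma_u\leq K)^j$ there is a site $x$ with $|x|\leq jR$ and $Z(x)\geq u^j$. By Lemma~\ref{lem:q},
\[
\big(u^\q\,\P(\sigma_u\leq K)\big)^j\leq\sum_{|x|\leq jR}\E Z(x)^\q\leq(2jR+1)^d.
\]
Let $j\to\infty$ and then $K\to\infty$.
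\end{proof}

\begin{lemma}\label{lem:exceptional}
Let $q>\q$. For all $t\geq2$ and $y\in\Z^d$ there is an event $E_t(y)$, of probability at least $ct^{-q}$, with the following properties. It is determined by the potential at sites of level at least $y\cdot\ell$ within distance $C\log t$ of $y$. On it, $Z(y,y')\geq t$ for some $y'$ with $|y'-y|\leq C\log t$.
\end{lemma}

\begin{proof}
Pick $q'\in(\q,q)$. By Lemma~\ref{lem:q} and \eqref{eq:super}, $\sup_x\E Z(x)^{q'}=\infty$. So it is impossible that $\P(Z(x)>\rho)\leq\rho^{-q}$ for all $x$ and all $\rho\geq2$. Fix $x$ and $\rho$ for which this fails. Let $Z^R$ be the weight of the bridges of length at most $R$. For $R$ large we still have $\P(Z^R(0,x)>\rho)\geq\rho^{-q}$.

Put $j\coloneqq\lceil\log t/\log\rho\rceil$, and let $E_t(y)$ be the event that $Z^R(y+ix,y+(i+1)x)>\rho$ for all $0\leq i<j$. These $j$ conditions are independent, and \eqref{eq:super} gives $Z(y,y+jx)\geq t$.
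\end{proof}

\subsection{Counting large partition functions}

For $0<s\leq u$, let
\[
N_k(s,u)\coloneqq\mathbf 1_{\tau_u>k}\,\#\{y\in L_k:Z_k(y)\geq s\}.
\]

\begin{proposition}\label{prop:count}
For every $\eps>0$ there is $C$ such that, for all $u\geq2$ and $0<s\leq u$,
\[
\sum_{k\geq0}\E N_k(s,u)\leq Cu^\eps s^{-\q-\eps}.
\]
\end{proposition}

\begin{proof}
Put $q\coloneqq\q+\eps/2$ and $t\coloneqq2\|\theta\|_1u/s$. Let $r\leq C\log t$ be an integer that bounds the distances in Lemma~\ref{lem:exceptional}. Condition on $\F_k$ and write $N=N_k(s,u)$. Among the $N$ sites that are counted, select at least $cr^{-d}N$ with mutual distances larger than $2r$. The events $E_t(y)$ attached to them are independent of each other and of $\F_k$. Since $B_k<u$ on $\{\tau_u>k\}$, we have $N\leq u/s\leq t^q$. Therefore at least one of the events occurs with conditional probability at least $cr^{-d}t^{-q}N$.

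If $E_t(y)$ occurs, then $Z(y')\geq st>\|\theta\|_1u$ for a site $y'\in L_{k'}$ with $k'\leq k+r+1$. By \eqref{eq:first}, this gives $\sigma_u\leq k'$. Also $\sigma_u\geq\tau_u>k$. We have shown that
\[
cr^{-d}t^{-q}\,\E N_k(s,u)\leq\P(k<\sigma_u\leq k+r+1).
\]
Summing over $k$ and applying Lemma~\ref{lem:restart} yields
\[
\sum_k\E N_k(s,u)\leq Cr^{d+1}t^qu^{-\q}\leq C(u/s)^{\q+\eps}u^{-\q}.\qedhere
\]
\end{proof}

We next remove the stopping time. For $p>0$, let
\[
\Sigma_n(p)\coloneqq\sum_{x\cdot\ell\leq n}\E Z(x)^p.
\]

\begin{corollary}\label{cor:sum}
\begin{itemize}
\item[(i)] If $\q=1$ and $0<p<1$, then $\Sigma_n(p)\leq n^{d(1-p)/p+o(1)}$.
\item[(ii)] If $1\leq p<\q$, then $\Sigma_n(p)\leq n^{\frac{\q-p}{\q-1}+o(1)}$.
\end{itemize}
\end{corollary}

\begin{proof}
By \eqref{eq:first} it suffices to bound $\sum_{k\leq n}\sum_{y\in L_k}\E Z_k(y)^p$. By \eqref{eq:apriori}, the sites with $|y|>Cn$ contribute $O(1)$, and there are $O(n^d)$ others. Take $u\coloneqq n^K$. By \eqref{eq:mean}, $\P(\tau_u\leq n)\leq Cn/u$. H\"older's inequality and $\E Z(y)^\q\leq1$ show that the event $\{\tau_u\leq n\}$ contributes at most $Cn^d(n/u)^{1-p/\q}$. This is $O(1)$ if $K=K(p)$ is large.

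On $\{\tau_u>n\}$, fix $s_0\leq1$ and sort the values $Z_k(y)\geq s_0$ into dyadic intervals. By Proposition~\ref{prop:count}, they contribute at most $Cu^\eps s_0^{p-\q-\eps}$, for any $\eps>0$. The values below $s_0$ contribute at most $Cn^ds_0^p$. If $p\geq1$, they also contribute at most $Cns_0^{p-1}$, by \eqref{eq:mean}. Take $s_0=n^{-d/p}$ for (i) and $s_0=n^{-1/(\q-1)}$ for (ii).
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:count}(i)]
Choose $p<1$ with $d(1-p)/p<1$ and put $A_k\coloneqq\sum_{y\in L_k}\E Z(y)^p$. Corollary~\ref{cor:sum}(i) gives $\liminf_kA_k=0$. We conclude by a fractional moment argument, as in \cite{CV06}. By \eqref{eq:last},
\[
B_{k+m}\leq\sum_{y,z\in L_k}Z_k(y)\theta(z-y)U^k_{k+m}(z).
\]
Take $p$-th powers term by term and use independence and \eqref{eq:UB}. For $m\geq2$ this gives
\[
\E U_{k+m}^p\leq CA_k\,\E U_{m-1}^p,
\]
where $C$ does not depend on $k$ or $m$. Fix $k$ with $CA_k<1$. Then $\E U_n^p$ decays exponentially, and the Borel--Cantelli lemma finishes the proof.
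\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}(ii)]
Fix $p\in(1,\q)$. By Jensen's inequality, Proposition~\ref{prop:OZ}(ii) and Corollary~\ref{cor:sum}(ii),
\[
cn^{1-\frac{(p-1)(d-1)}2}\leq\Sigma_n(p)\leq n^{1-\frac{p-1}{\q-1}+o(1)}.
\]
Hence $\frac1{\q-1}\leq\frac{d-1}2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}(iii)]
Fix $\eps\in(0,2-\q)$. Before time $\tau_u$, all values $Z_k(y)$ are smaller than $u$. By Proposition~\ref{prop:count}, with $s$ ranging over $u/2,u/4,\dots$,
\[
\E\sum_{k<\tau_u}\sum_{y\in L_k}Z_k(y)^2\leq\sum_s4s^2\sum_k\E N_k(s,u)\leq Cu^\eps\sum_ss^{2-\q-\eps}\leq Cu^{2-\q}.
\]
So \eqref{eq:QV} gives $\E M^2_{\tau_u\wedge N}\leq Cu^{2-\q}$. On $\{\tau_u\leq N\}$ we have $M_{\tau_u}\geq cu$, and therefore $\P(\tau_u\leq N)\leq Cu^{-\q}$. Letting $N\to\infty$ gives the tail bound for $B^*$, and hence for $\sup_nW_n$.
\end{proof}

\section{Proof of Theorem~\ref{thm:stable}}\label{sec:stable}

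\subsection{A finite-size criterion}\label{sec:criterion}

\begin{proposition}\label{prop:criterion}
Let $p\in(p_d,2]$ and $\kappa\in(1,2)$ with $\kappa\leq\kappa(p)$. Assume that $\Sigma_n(p)=o(n^{\kappa-1})$ at some $\beta\geq0$. Then $(W_n)$ is $L^p$-bounded for all $\beta'$ in a neighborhood of $\beta$.
\end{proposition}

\begin{proof}
For integers $j,n\geq0$ and $k\geq1$, define
\[
\alpha_n\coloneqq\sum_{y\in L_n}\E G(0,y)^p,\qquad a_j\coloneqq\sum_{|y\cdot\ell-j|<1}\E G(0,y)^p,\qquad\rho_k\coloneqq\sum_{j<k}a_j(k-j)^{1-\kappa}.
\]
These are finite by \eqref{eq:apriori}. Note that $a_0\geq1$ and that $\sum_{y\in L_{m+j}}\E G(x,y)^p\leq a_j$ for $x\in L_m$. We claim that
\begin{equation}\label{eq:recursion}
\sum_{n=k+1}^N\alpha_n\leq C_0\rho_k\Big(1+\sum_{i<N}\alpha_i\Big),
\end{equation}
where $C_0$ does not depend on $k$ or $N$ and is locally uniform in $\beta$.

Fix $n>k$. Let $\mathcal G$ be generated by the potential at levels at least $n-k$, and set $H(z,y)\coloneqq\E[G(z,y)|\mathcal G]$. For $0\leq i\leq n-k$, put
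\[
\Theta_i\coloneqq\sup_{z\in L_i}\sum_{y\in L_n}\E H(z,y)^p.
\]
We apply the observation at the start of Section~\ref{sec:martingale} twice.

\smallskip\emph{Step 1.} Let $y\in L_n$. Consider the Doob martingale of $G(0,y)$ that starts from $\mathcal G\vee\F_0$ and reveals $L_0,\dots,L_{n-k-1}$ in this order. By \eqref{eq:last}, its initial value is at most $\sum_{z\in L_0}\theta(z)H(z,y)$. Its increment at $x\in L_i$ is bounded in absolute value by
\[
\Big(\sum_{z\in L_i}G_i(0,z)\theta(x-z)\Big)\Big(\sum_{z'\in L_{i+1}}\theta(z'-x)H(z',y)\Big).
\]
The two factors are independent. Apply \eqref{eq:vBE} and sum over $y$ to get
\begin{equation}\label{eq:step1}
\alpha_n\leq C\Theta_0+C\sum_{i<n-k}\alpha_i\Theta_{i+1}.
\end{equation}

\smallskip\emph{Step 2.} Let $z\in L_i$ with $i\leq n-k$. Consider the Doob martingale of $G(z,y)$ that starts from the potential at levels at least $n$ and reveals $L_{n-1},\dots,L_{n-k}$ in this order. Its final value is $H(z,y)$. By \eqref{eq:first}, its initial value is at most $\sum_{x\in L_n}\E G(z,x)\,\theta(y-x)$. Its increment at $x\in L_m$ is bounded in absolute value by
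\[
\Big(\sum_{x'\in L_m}\E G(z,x')\,\theta(x-x')\Big)\Big(\sum_{x''\in L_{m+1}}\theta(x''-x)G^{m+1}(x'',y)\Big),
\]
because the levels below $m$ have not been revealed. Proposition~\ref{prop:OZ}(i) and the bound $\sum_{x\in L_m}\E G(z,x)\leq C$ give
\[
\sum_{x\in L_m}(\E G(z,x))^p\leq C(1+m-i)^{-\kappa}.
\]
Apply \eqref{eq:vBE}, sum over $y$ and write $j=n-m-1$. The initial value is absorbed into the term $j=0$, and we obtain
\begin{equation}\label{eq:step2}
\Theta_i\leq C\sum_{j<k}a_j(n-i-j)^{-\kappa}.
\end{equation}
For fixed $i$, the sum of the right-hand side over $n\geq i+k$ is at most $C\rho_k$. Thus \eqref{eq:step1} and \eqref{eq:step2} imply \eqref{eq:recursion}.

\smallskip\emph{Step 3.} By \eqref{eq:both}, we have $\sum_{j\leq n}a_j\leq C\sum_{r\geq1}e^{-cr}\Sigma_{n+r}(p)$, which is $o(n^{\kappa-1})$ at $\beta$. Hence
\[
\sum_{k\leq n}\rho_k\leq Cn^{2-\kappa}\sum_{j\leq n}a_j=o(n),
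\]
and we can fix $k$ with $C_0\rho_k<1$. By \eqref{eq:apriori} and dominated convergence, $\rho_k$ is continuous in $\beta$, so the inequality persists in a neighborhood. There, \eqref{eq:recursion} gives $\sum_n\alpha_n<\infty$. Since $Z_k(y)\leq G(0,y)$, \eqref{eq:QV} with $\tau=\infty$ shows that $(B_N)$ is $L^p$-bounded. The same holds for $(W_n)$ by \eqref{eq:UB}.
\end{proof}

\subsection{Second and third moments}

For $d=4$ and $p=2$, the criterion asks for $\Sigma_n(2)=o(\sqrt n)$, which Corollary~\ref{cor:sum} provides only when $\q<3$. Larger values of $\q$ are handled by part (ii) of the next lemma. The mechanism is the one behind the marginal relevance of disorder in pinning models, which enters the analysis of the directed polymer through \cite{BT10,BS11}.

\begin{lemma}\label{lem:chaos}
Assume $\beta>0$.
\begin{itemize}
\item[(i)] If $\q\geq2$, then $\sum_x(\E Z(x))^2<\infty$.
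\item[(ii)] If $\q\geq3$, then $\Sigma_n(2)=o(\sqrt n)$.
\end{itemize}
\end{lemma}

\begin{proof}
We begin with (ii). A \emph{cut point} of a bridge is an interior site that splits it into two bridges. Such a site is visited exactly once. For a bridge $\pi$ from $0$ to $x$, let $\P_\pi$ have density $w(\pi)/\E w(\pi)$ with respect to $\P$. This is a product measure, and
\[
\E Z(x)^3=\sum_\pi\E w(\pi)\;\E_\pi Z(x)^2.
\]
Under $\P_\pi$, the potential at a cut point of $\pi$ has the law $\nu(dv)\propto e^{-\beta v}\P(V(0)\in dv)$. Let $\phi(v)$ be the function $e^{-\beta v}$, centered and normalized in $L^2(\nu)$. Let $\delta>0$ be the ratio of the standard deviation of $e^{-\beta v}$ to its mean under $\nu$. For sets $I$ of cut points of $\pi$, the products $\phi_I\coloneqq\prod_{z\in I}\phi(V(z))$ are orthonormal in $L^2(\P_\pi)$.

For every bridge $\pi'$ we have $\E_\pi[w(\pi')\phi_I]\geq0$, because each $z\in I$ contributes the covariance of two non-increasing functions of $V(z)$. If all sites of $I$ are also cut points of $\pi'$, this expectation equals $\delta^{|I|}\E_\pi w(\pi')$. Write $I=\{x_1,\dots,x_{k-1}\}$ in increasing order of level, with $x_0=0$ and $x_k=x$. Bessel's inequality gives
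\[
\E_\pi Z(x)^2\geq\sum_I\delta^{2(k-1)}\prod_{i=1}^k\big(\E_\pi Z(x_{i-1},x_i)\big)^2.
\]
The $i$-th factor depends only on the piece of $\pi$ between $x_{i-1}$ and $x_i$, and $\E w(\pi)$ factorizes over these pieces. Summing over $\pi$, we obtain
\begin{equation}\label{eq:third}
\E Z(x)^3\geq\sum_{k\geq1}\delta^{2(k-1)}F^{*k}(x),\qquad F(x)\coloneqq\sum_\pi\E w(\pi)\big(\E_\pi Z(x)\big)^2,
\end{equation}
where the last sum is over bridges from $0$ to $x$.

Suppose that $\delta^2\sum_xF(x)>1$. Then the same holds for the sum over a finite set, and \eqref{eq:third} shows that $\sum_{|x|\leq Ck}\E Z(x)^3$ grows exponentially in $k$. This contradicts Lemma~\ref{lem:q}. So $F$ is summable.

For $x\neq0$ we have $\E Z(x)^2=\sum_\pi\E w(\pi)\,\E_\pi Z(x)$. By the Cauchy--Schwarz inequality, for $k\geq1$,
\[
\Big(\sum_{x\in L_k}\E Z(x)^2\Big)^2\leq\Big(\sum_{x\in L_k}\E Z(x)\Big)\Big(\sum_{x\in L_k}F(x)\Big)\leq C\sum_{x\in L_k}F(x).
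\]
The sequence $(\sum_{x\in L_k}\E Z(x)^2)_k$ is therefore square-summable, and its partial sums are $o(\sqrt n)$.

\smallskip For (i), apply Bessel's inequality in $L^2(\P)$ instead, with $\phi$ and $\delta$ defined from the law of $V(0)$ and with $I$ ranging over all finite sets of sites. This gives \eqref{eq:third} with $\E Z(x)^2$ on the left and with $F(x)=(\E Z(x))^2$ for $x\neq0$. As before, $F$ must be summable.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
If $d\leq3$, then $\kappa(2)\leq1$. Applying Proposition~\ref{prop:OZ}(ii) along $n=6^j$ gives $\sum_x(\E Z(x))^2=\infty$. So (i) follows from Lemma~\ref{lem:chaos}(i).

For (ii), let $d\geq4$, so that $\kappa(2)\geq3/2$. Assume first that $\q>2$. Then $\Sigma_n(2)=o(\sqrt n)$. Indeed, if $\beta=0$, then $\Sigma_n(2)$ is bounded by Proposition~\ref{prop:OZ}(i) and \eqref{eq:first}. If $\beta>0$ and $\q\geq3$, use Lemma~\ref{lem:chaos}(ii). If $2<\q<3$, use Corollary~\ref{cor:sum}(ii). Proposition~\ref{prop:criterion} now applies with $p=2$ and $\kappa=3/2$.

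If $p_d<\q\leq2$, let $p<\q$ and $\kappa\coloneqq\kappa(p)\wedge\frac32$. For all $p$ close enough to $\q$ we have $p>p_d$ and $\frac{\q-p}{\q-1}<\kappa-1$. Corollary~\ref{cor:sum}(ii) then verifies the assumption of Proposition~\ref{prop:criterion}.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:OZ}}

We use the renewal structure of the annealed model, as in \cite{F08,IV08,Zy09}. The tail estimate below follows the regeneration scheme of \cite{SZ99}.

\smallskip A bridge without cut points is called \emph{irreducible}. Let $f(x)$ be the expected total weight of the irreducible bridges from $0$ to $x$. Every bridge splits uniquely into irreducible ones, so $\E Z(x)=\sum_{k\geq0}f^{*k}(x)$. By \eqref{eq:mean} and \eqref{eq:first}, $\sum_{x\in L_k}\E Z(x)$ is bounded above and below. This excludes both $\sum_xf(x)<1$ and $\sum_xf(x)>1$, so $f$ is a probability distribution.

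\begin{lemma}\label{lem:gap}
It holds that $\sum_xf(x)e^{c|x|}\leq C$.
\end{lemma}

\begin{proof}
Fix $N\in\N$. Let $Q$ be the probability measure on bridges from $0$ stopped at level $N$ that is proportional to $\E w(\pi)$. For $1\leq k<N$, condition on the initial piece $\eta$ stopped at level $k$, and let $y$ be its endpoint. By \eqref{eq:mean} and \eqref{eq:last}, all continuations together have expected weight at most $C\,\E w(\eta)$, counting the weight of $\eta$. Those that are bridges have expected weight $\E w(\eta)\,\E B_N(y)\geq c\,\E w(\eta)$. So $y$ is a cut point with conditional probability at least some $c_0>0$.

If $y$ is not a cut point, the path returns to $y$ or goes below its level. Let $k'\leq N$ be the smallest integer that exceeds all levels visited before this first happens. The occurrence of such a failure and the value of $k'$ are determined by the path stopped at level $k'$.

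Suppose that $k'>k+r$ with $r\geq2$. Cut the continuation when it first reaches level $k+r$ and after its last visit below that level. The first part is a bridge from $y$. The middle part joins two sites of $L_{k+r}$ and has length at least $r-1$. Its weight is therefore bounded by a deterministic kernel of total mass $Ce^{-\lambda r}$. The weights of $\eta$, of the first part and of the last part depend on disjoint slabs. By \eqref{eq:mean}, the conditional probability of a failure with $k'>k+r$ is at most $Ce^{-\lambda r}$.

Hence, for small $\eps>0$,
\[
E_Q\big[e^{\eps(k'-k)};\,y\text{ is not a cut point}\,\big|\,\eta\big]\leq1-c_0/2.
\]
Start with $k=1$ and try again at $k'$ after each failure, until a cut point is found or $k'=N$. The final level has a bounded exponential moment. Thus $Q(\text{no cut point below level }r)\leq Ce^{-\eps r}$ for $r<N-1$.

An irreducible bridge that ends in $L_r$, followed by any bridge stopped at level $N$, has no cut point below level $r$. By \eqref{eq:mean} we get $\sum_{x\in L_r}f(x)\leq Ce^{-\eps r}$. The claim follows, since $f(x)\leq Ce^{\gamma x\cdot\ell-\lambda|x|}$ by \eqref{eq:apriori}.
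\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:OZ}]
Let $(X_k)$ be the random walk with step distribution $f$, and let $v$ be its drift. Let $e$ be a unit step that maximizes $e\cdot\ell$. For each unit step $e'$, the steps $(e,e,e',e,e)$ form a bridge. This bridge is irreducible for $e'=-e$, and so is the single step $e$. It follows that $f\geq c$ on a fixed finite set that contains $e$ and $3e$ and spans $\R^d$. Its affine span is then $\R^d$ as well. In particular $v\cdot\ell\geq c$, and the standard bound on the concentration function gives $\sup_xP(X_k=x)\leq Ck^{-d/2}$.

If $X_k=x$, then one of the two halves of the walk deviates from its mean by at least $|x-kv|/2$. By Lemma~\ref{lem:gap} and Bernstein's inequality,
\[
P(X_k=x)\leq Ck^{-d/2}\exp\Big(-c\min\Big\{\frac{|x-kv|^2}k,\,|x-kv|\Big\}\Big).
\]
Summing over $k$ gives $\E Z(x)\leq C(1+|x|)^{-(d-1)/2}$, and (i) follows from \eqref{eq:both}.

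For (ii), let $D_n$ be the set of sites with level in $[n/5,n]$ that lie within distance $K\sqrt n$ of the line $\R v$. For $K$ and $n$ large, Chebyshev's inequality gives $P(X_k\in D_n)\geq1/2$ whenever $n/4\leq k\,v\cdot\ell\leq n/2$. Hence $\sum_{x\in D_n}\E Z(x)\geq cn$. Since $|D_n|\leq Cn^{(d+1)/2}$, H\"older's inequality yields
\[
\sum_{x\in D_n}(\E Z(x))^p\geq cn^{p-(p-1)(d+1)/2}=cn^{1-\kappa(p)}.\qedhere
\]
\end{proof}

\end{document}
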